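# Asymptotic Completeness in the Cerenkov Regime: Massless Bosons and Quantum Friction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove asymptotic completeness for a non-relativistic particle coupled to a massless scalar Bose field in three dimensions, below any prescribed energy and for sufficiently small coupling. The particle may be faster than the bosons. The form factor behaves like $|k|^\beta$ at the origin, with $\beta>11/2$, and has no infrared cutoff. Every state evolves into a Fock state of free bosons and a dressed particle whose speed is strictly below that of the bosons. It follows that, in this energy range, the mass shell ends at a sharp critical momentum and that the rest of the spectrum of every fiber Hamiltonian is absolutely continuous.

## I Introduction

We consider a quantum particle of mass one, coupled linearly and translation invariantly to a field of massless bosons of speed one. A particle faster than the bosons can emit them spontaneously. It should therefore slow down until emission is kinematically forbidden, and then move uniformly. In mathematical terms, the wave operators built on the *subluminal* part of the mass shell should be unitary, even at energies where superluminal motion is possible. We prove this statement.

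Our main result is the following. Given an energy $\Sigma$, and for small enough coupling, every state of energy at most $\Sigma$ is a scattering state of free bosons and one dressed particle of momentum at most $P_c$. Here $P_c$ is the momentum at which the renormalized velocity equals one. The theorem holds at every total momentum. It excludes, in particular, an infinite cascade of softer and softer bosons during which the speed of the particle decreases to one.

The model was studied by De Roeck, Fröhlich and Pizzo [3], for the same range of infrared exponents. They excluded mass shells at momenta $|P|>1+\delta$ whose eigenvectors are differentiable in $P$, except in a strip along the boundary of the spectrum. Our theorem removes both restrictions, under somewhat stronger assumptions on the form factor. It also determines the long-time dynamics, for which the slowing down was known in the kinetic limit [7].

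For a freely moving particle and massless bosons, asymptotic completeness was proven by Fröhlich, Griesemer and Schlein [11], with an infrared cutoff and at energies that force the speed to be below $1/3$. Scattering states without infrared cutoff were constructed in [16]. For massive bosons, completeness is known below the two-boson threshold [6], and the decay of the embedded mass shell was established by Mourre theory in [5]. The works [2, 5] also treat a friction model in which the bosons do not propagate in the space of the particle. For the massless spin-boson model, completeness was obtained in [4, 8]. Classical Cerenkov friction is analyzed in [10]. The termination of the mass shell is posed as a problem for the Bose polaron in [12] and is proven for the Fröhlich polaron in [18]. We know of no earlier completeness theorem for massless bosons that covers the Cerenkov regime.

The admissible coupling depends on $\Sigma$, and the exponent $11/2$ reflects our method. Acoustic phonons ($\beta=1/2$) and the infrared singular case ($\beta=-1/2$) are not covered.

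## II Description of the model and result

### II.1 Hilbert space and fiber decomposition

Let $\mathcal F$ be the bosonic Fock space over $L^2(\mathbb R^3)$, with vacuum $\Omega$ and annihilation operators $a_k$. The state space is $\mathcal H=L^2(\mathbb R^3_x)\otimes\mathcal F$. Diagonalizing the total momentum identifies $\mathcal H$ with $L^2(\mathbb R^3_P;\mathcal F)$. Then $x=i\nabla_P$, and $b_k=e^{ik\cdot x}a_k$ is the annihilation operator in each fiber. We write $N$, $H^f$, $P^f$ for the second quantizations of $1$, $|k|$, $k$.

### II.2 Hamiltonians

The Hamiltonian is $H=\int^\oplus H_P\,dP$, where

$$H_P=H^0+g\phi(\rho),\qquad H^0=\tfrac12\mathbf p^2+H^f,\qquad \mathbf p=P-P^f,$$

and $\phi(\rho)=b^*(\rho)+b(\rho)$. The form factor satisfies the following conditions.

1. $\rho$ is real and radial, and vanishes for $|k|\ge\Lambda$.
2. $\rho\in C^4(\mathbb R^3\setminus\{0\})$ and $|\partial^\alpha\rho(k)|\le C|k|^{\beta-|\alpha|}$ for $|\alpha|\le4$, with $\beta>11/2$.
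3. $|\rho(k)|\ge c|k|^\beta$ near $k=0$, with $c>0$.

An example is $|k|^\beta$ times a smooth ultraviolet cutoff. The operator $H_P$ is self-adjoint on the domain of $H^0$, and $H_P\ge-Cg^2$.

### II.3 Result

For small $g$, Proposition III.1 provides a number $P_c=1+O(g^2)$, a radial function $E$, and unit vectors $\psi_p$ such that

$$H_p\psi_p=E(p)\psi_p\quad\text{for }|p|\le P_c,\qquad |\nabla E(p)|<1\iff|p|<P_c .$$

The asymptotic space, the asymptotic Hamiltonian and the identification map are

$$\mathcal F^{as}_P=\mathbf 1(|\mathbf p|\le P_c)\mathcal F,\qquad H^{as}_P=E(\mathbf p)+H^f,$$

$$J_P\,b^*_{k_1}\cdots b^*_{k_n}\Omega=b^*_{k_1}\cdots b^*_{k_n}\,\psi_{P-k_1-\dots-k_n}.$$

**Theorem II.1.** *Fix $\Sigma\ge1$. There is $g_*>0$ such that the following holds for $0<|g|<g_*$ and every $P\in\mathbb R^3$.*

*(i) The limits*
$$W_P^\pm\Phi=\lim_{t\to\pm\infty}e^{itH_P}J_Pe^{-itH^{as}_P}\Phi$$
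*exist for $\Phi\in\mathcal F_P^{as}$ of bounded energy. They extend to isometries that intertwine $H_P^{as}$ and $H_P$.*

*(ii) $W^\pm_P$ map $\mathbf 1(H^{as}_P\le\Sigma)\mathcal F^{as}_P$ onto $\mathbf 1(H_P\le\Sigma)\mathcal F$. In particular, the scattering operator $W_P^{+*}W_P^-$ is unitary at energies up to $\Sigma$.*

**Corollary II.2 (spectrum).** *In $(-\infty,\Sigma]$, the operator $H_P$ has no singular continuous spectrum. If $|P|\le P_c$, its only eigenvalue there is the simple ground state energy $E(P)$. If $|P|>P_c$, it has no eigenvalue there.*

**Corollary II.3 (friction).** *Let $\Psi\in\mathbf 1(H\le\Sigma)\mathcal H$, $\Psi_t=e^{-itH}\Psi$ and $W^+=\int^\oplus W_P^+dP$. The asymptotic velocity exists: for every $l\in\mathbb R^3$,*
$$\lim_{t\to\infty}e^{itH}e^{il\cdot x/t}\Psi_t=W^+e^{il\cdot\nabla E(\mathbf p)}W^{+*}\Psi .$$
*It is strictly subluminal, and the boson number stays bounded in probability:*
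$$\lim_{v\uparrow1}\limsup_{t\to\infty}\|\mathbf 1(|x|\ge vt)\Psi_t\|=0,\qquad \lim_{n\to\infty}\sup_t\|\mathbf 1(N>n)\Psi_t\|=0 .$$

#### II.3.1 Main ingredients of the proof

(a) A dressing transformation removes the virtual bosons exactly, up to and including the critical momentum. What remains is a Cerenkov vertex, acting on superluminal momenta, and small collision terms.

(b) Fermi's golden rule holds for this vertex with a small *relative* error, uniformly down to the threshold and in the presence of arbitrarily many other bosons.

(c) Near the threshold, a fixed fraction of all emissions carries the particle below it. Cerenkov emission therefore acts as a strict contraction, and the cascade can be summed.

### II.4 Notation

1. For $K=(k_1,\dots,k_n)$ we set $\bar K=\sum k_i$, $|K|=\sum|k_i|$ and $b(K)=b_{k_1}\cdots b_{k_n}$.
2. A function $F(p,r)$ is identified with the operator $F(\mathbf p,H^f)$. Then $b_kF=F_kb_k$, where $F_k=F(\mathbf p-k,H^f+|k|)$.
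3. Constants $C,c>0$ may depend on $\rho$ and $\Sigma$, but not on $g$, $P$ or the spectral parameter. The coupling $|g|$ is always assumed small, and derivatives are understood in the weak sense.
4. We usually drop the index $P$.

### II.5 Structure of the paper

Section III collects the tools and explains the strategy. The central estimate is Theorem IV.5. In Section V we deduce Theorem II.1 and its corollaries. The preparatory results stated in Section III are proven in the Appendix.

## III Strategy of the proof

### III.1 Dressed states and key properties

Given $P_c$, we put
$$q=q(p)=(|p|-P_c)_+,\qquad \gamma=|g|\min(q,1)^{\beta+1}.$$

**Proposition III.1.** *There are a number $P_c$, a radial function $E$, real unit vectors $\psi_p$ and real functions $u_p(k)$, defined for all $p\in\mathbb R^3$ and covariant under rotations, with the following properties.*

*(P1) $\|E-p^2/2\|_{W^{3,\infty}}\le Cg^2$, and $|\nabla E|=1$ for $|p|=P_c$.*

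*(P2) $(H_p-E(p))\psi_p=\big(\phi(u_p)-\langle\psi_p,\phi(u_p)\psi_p\rangle\big)\psi_p$. Here $u_p$ is supported in $|k|\le\min(\Lambda,Cq)$, equals $g\rho$ for $|k|\le64q$, and satisfies*
$$|\partial_p^\alpha\partial_k^{\alpha'}u_p(k)|\le C|g|\,|k|^{\beta-|\alpha'|}q^{-|\alpha|},\qquad|\alpha|+|\alpha'|\le4. \tag{III.1}$$

*(P3) $\psi_p=\Omega$ for $|p|\ge2$, and $\psi_p$ contains only bosons with $|k|\le\Lambda$. For $n\ge0$ and $|\alpha|,|\alpha'|\le2$ (with $\alpha'=0$ if $n=0$),*
$$\|(N+1)\partial_p^\alpha\partial_{k_1}^{\alpha'}b(K)(\psi_p-\Omega)\|\le(C|g|)^{\max(n,1)}\,|k_1|^{-2|\alpha'|}\prod_{i=1}^n|k_i|^{\beta-2-2|\alpha|}.$$

We use $E$ and $\psi_p$ to define $H^{as}$ and $J$ on the whole Fock space.

### III.2 Technical tools

**($\mathcal I$) Wick operators.** For a kernel with $m$ creation and $n$ annihilation variables, let
$$\mathrm{Op}(w)=\iint b^*(K)\,w(\mathbf p,H^f;K,K')\,b(K')\,dK\,dK' .$$
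Suppose that $w$ vanishes unless $r\le R$ and all boson momenta are at most $\Lambda$. Then (compare [1])
$$\|\mathrm{Op}(w)\|\le(R+m\Lambda)^{m/2}(R+n\Lambda)^{n/2}\sup_{p,r}\|w(p,r;\cdot)\|_{L^2(\prod dk/|k|)}. \tag{III.2}$$
This follows from the Schwarz inequality and
$$\int_{|k_i|\le\Lambda}\prod_i|k_i|\,\|\mathbf 1(H^f\le R)b(K)\Phi\|^2dK\le(R+m\Lambda)^m\|\Phi\|^2 .$$
Hence $\sum\mathrm{Op}(w_{mn})/m!n!$ converges in norm if the kernel norms grow at most exponentially. All series below are of this type. Note that $|k|^{\beta-6}$ is locally in $L^2(dk/|k|)$.

**($\mathcal{II}$) Local annihilation operators.** Let $h(k)=|k|^{1/2}h_0(k)$, where $h_0\in C_0^\infty$ is radial, $0\le h_0\le1$, and $h_0=1$ for $|k|\le\Lambda$. With $y=i\nabla_k$, define maps from $\mathcal F$ to $L^2(dk;\mathcal F)$ by
$$(B\Phi)(k)=h(k)b_k\Phi,\qquad A_j=\langle y\rangle^{-j}B .$$
Then $B^*B\le H^f$. Writing $\mathsf H^j$ for the Sobolev spaces in the variable $k$, we have
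$$\Big|\int\langle b_k\Psi,f(k)\rangle\,dk\Big|\le\|A_j\Psi\|\,\|f/h\|_{\mathsf H^j}. \tag{III.3}$$
Since $\beta>11/2$, we can fix $s$ and $\epsilon$ with
$$1<s<\tfrac98,\qquad0<\epsilon<\tfrac1{48},\qquad6s+12\epsilon<\beta+\tfrac12 . \tag{III.4}$$
We set $A=A_s$.

**($\mathcal{III}$) Oscillatory integrals.**

**Lemma III.2.** *Let $\mathcal E$ be radial, with $\operatorname{Im}\mathcal E\le0$ and $\|\mathcal E-p^2/2\|_{W^{3,\infty}}$ small. The following bounds hold uniformly in $p,y\in\mathbb R^3$, $t>0$ and bounded $a>0$.*

*(a) $\int_{|k|\le a}f(\operatorname{Re}\mathcal E(p-k)+|k|)\,dk\le Ca^2\int_{\mathbb R}f$ for $f\ge0$.*

*(b) If $F$ is supported in $|k|\le a$ and $|\partial^\alpha F|\le|k|^{d-|\alpha|}$ for $|\alpha|\le2$, with $d\ge0$, then*
$$\Big|\int F(k)\,e^{iy\cdot k-it(\mathcal E(p-k)+|k|)}dk\Big|\le Ca^{d+1/2}t^{-3/2}.$$

*(c) For fixed $F\in C_0^\infty$, the kernel $(Fe^{-it\mathcal E})(p-k-k')$ defines an operator on $L^2$ of norm at most $C_Ft^{-3/2}$.*

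**($\mathcal{IV}$) The self-energy.** Put $\Delta=E(p-k)+|k|-E(p)$ and $\ell=|g|^{1/4}q^3$. For a real kernel $v$ that vanishes when $q=0$, let
$$S[v]=\int\frac{v(k)^2}{\Delta-i\ell}\,dk .$$
We define $S(p)=S[u_p]$, $\Gamma=\operatorname{Im}S\ge0$ and $\mathcal E=E-S$.

**Lemma III.3.** *We have*
$$|S|\le C|g|^{7/4}\min(q,1)^{2\beta},\qquad\|S\|_{W^{3,\infty}}\le C|g|,\qquad\Gamma\le C\gamma^2 .$$
*There is $q_1\in(0,1/8]$, depending only on $\rho$, such that for $p^2/2\le\Sigma+4$ the shell*
$$\tfrac32\min(q,q_1)\le|k|\le\tfrac74\min(q,q_1) \tag{III.5}$$
*contributes at least $c\gamma^2$ to $\Gamma(p)$.*

In particular, Lemma III.2 applies to both $E$ and $\mathcal E$.

**($\mathcal V$) Norms.** Unless stated otherwise,
$$z=\lambda+i\eta,\qquad\lambda\in I:=[-1,\Sigma+1],\qquad0<\eta\le1. \tag{III.6}$$
Let $\delta=H^{as}-\lambda$. On the form domain $\mathcal X$ of $H^0$ we use
$$\|\Phi\|_*^2=\|A\Phi\|^2+\|\Theta\Phi\|^2,\qquad\Theta^2=\eta+\gamma^2+\frac{\delta^2}{1+H^0},\qquad\|\Phi\|_\Gamma=\|e^{-H^f}\Gamma^{1/2}\Phi\| .$$
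The norm dual to $\|\cdot\|_*$ is denoted by $\|\cdot\|^*$. We write $Y=O_*(\kappa)$ if $|\langle\Psi,Y\Phi\rangle|\le C\kappa\|\Psi\|_*\|\Phi\|_*$.

### III.3 Description of strategy

We use Kato's theory of smooth perturbations [14], as Iorio and O'Carroll did for weakly coupled $N$-body systems [13]. The theory does not apply directly, because $\phi(\rho)$ acts even when no boson is near the particle.

Let $\chi=\chi(H^0)$ be a smooth cutoff with values in $[0,1]$, equal to $1$ for $H^0\le\Sigma+3$ and to $0$ for $H^0\ge\Sigma+4$. The dressing transformation and the Cerenkov vertex are
$$D=1+(J-1)\chi,\qquad U=\int b_k^*\,u_{\mathbf p}(k)\,\chi\,dk .$$
We show that $L(z):=D^*(H-z)D$ equals $H^{as}-z+U+U^*$, up to an error that is small for $\|\cdot\|_*$.

The vertex is not a small perturbation over infinite times, since a superluminal particle radiates with probability one. We therefore introduce the damped propagator
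$$G=(T-z)^{-1},\qquad T=\mathcal E(\mathbf p)+H^f,$$
and use the identity
$$(1+U^*G)\,G^{-1}(1+GU)=H^{as}-z+U+U^*+(U^*GU-S). \tag{III.7}$$
Factorizations of this form are used below the spectrum in the method of interior-boundary conditions [15]. Here $z$ approaches the continuous spectrum. The smallness of $U^*GU-S$ is our version of the golden rule.

It remains to invert $1+GU$. At $g=0$, a particle of momentum $1+q$ can emit any frequency in $(0,2q)$, and it becomes subluminal if the frequency exceeds $q+q^2/2$. For small $q$, this happens with a probability bounded away from zero. For larger $q$, the particle loses a definite amount of energy on average. The seminorm $\|\cdot\|_\Gamma$ detects both effects.

## IV Resolvent estimates

### IV.1 The dressed Hamiltonian

The Wick kernels of $J$ are $\langle\Omega,b(K)\psi_p\rangle$. By (P3) and (III.2), $J$ is bounded on vectors of bounded energy, and $\|(1+H^0)(D-1)\|\le C|g|$. Thus $D$ is invertible on $\mathcal F$ and on $\mathcal X$.

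**Lemma IV.1.** $L(z)=H^{as}-z+U+U^*+O_*(|g|)$.

*Proof.* Since $\eta(D^*D-1)=O_*(|g|)$, it suffices to consider $L(\lambda)$. Put
$$\xi(p,r)=\Omega+\chi(p^2/2+r)(\psi_p-\Omega),\qquad\xi_K=\xi(p-\bar K,r+|K|),$$
so that $Db^*(K)\Omega=b^*(K)\xi(P-\bar K,|K|)$.

In a matrix element of $H-\lambda$ between two such vectors, commute $H$ through the operators $b^*(K)$ and normal order. The bosons that are contracted directly only shift $(p,r)$. This gives $L(\lambda)=\sum\mathrm{Op}(w_{mn})/m!n!$, with
$$
\begin{aligned}
w_{mn}={}&\big\langle b(K')\xi_K,\,(H_{p-\bar K-\bar K'}+r+|K|+|K'|-\lambda)\,b(K)\xi_{K'}\big\rangle\\
&+g\sum_i\rho(k_i)\langle b(K')\xi_K,b(K\setminus k_i)\xi_{K'}\rangle
+g\sum_j\rho(k'_j)\langle b(K'\setminus k'_j)\xi_K,b(K)\xi_{K'}\rangle .
\end{aligned}\tag{IV.1}
$$

*Terms with $m,n\ge1$.* These kernels vanish unless $r\le\Sigma+4$ and $|p|\le C(m+n)$. Let $\mu=\min(|k_1|,|k_1'|)$. A derivative in $k_1$ acts on $\xi_K$ as a derivative in $(p,r)$, and on $b(K)\xi_{K'}$ as a derivative in a boson variable. The same holds for $k_1'$ with the roles exchanged. For $|\alpha|,|\alpha'|\le2$, (P3) therefore gives
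$$|\partial^\alpha_{k_1}\partial^{\alpha'}_{k_1'}w_{mn}|\le(C|g|)^{m+n}(|k_1||k_1'|)^{\beta-2}\mu^{-2|\alpha|-2|\alpha'|}\prod_{\text{other }k}|k|^{\beta-6}.$$
Apply (III.2) in the other variables. The sum of these terms is then $B^*MB$, where $M$ has an operator-valued kernel with
$$\|\partial^\alpha_{k_1}\partial^{\alpha'}_{k_1'}M(k_1,k_1')\|\le Cg^2(|k_1||k_1'|)^{\beta-5/2}\mu^{-2|\alpha|-2|\alpha'|}.$$
Its dyadic piece $|k_1|\sim a$, $|k_1'|\sim a'$ maps $\mathsf H^{-j}$ to $\mathsf H^j$ with norm at most $Cg^2(aa')^{\beta-1}\min(a,a')^{-4j}$. This holds for $j=0,2$, and hence for $j=s$ by interpolation. Since $4s<\beta-1$, the sum is $O_*(g^2)$.

*The term $m=n=0$.* By (P2), $w_{00}=\delta$ where $\chi=1$. Elsewhere, $w_{00}=\delta+O(|g|)$ and $\Theta\ge c$.

*Terms with $n=0<m$.* By (P2), with $e_p=\langle\psi_p,\phi(u_p)\psi_p\rangle$,
$$
\begin{aligned}
w_{m0}={}&\chi\langle\xi_K,(\delta+\phi(u_p)-e_p)b(K)\psi_p\rangle+\chi\sum_iu_p(k_i)\langle\xi_K,b(K\setminus k_i)\psi_p\rangle\\
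&+\mathbf 1_{m=1}(1-\chi)\,g\rho(k_1)\langle\xi_K,\Omega\rangle .
\end{aligned}
$$
We use (III.3) with $j=2$ in the variable $k_1$, and (III.2) in the other variables. On the support of $\chi$,
$$|\delta|+|e_p|+\|u_p\|_{L^2(dk/|k|)}\le C\Theta .$$
So the first and third terms contribute at most $C|g|\|A_2\Psi\|\|\Theta\Phi\|$ to $\langle\Psi,L\Phi\rangle$. The same holds for the second term when $m\ge2$, because by symmetry we may take $i=2$.

For $m=1$, the second term is $\chi u_p(k)(1+f)$, with $f=\langle\xi_k,\psi_p\rangle-1$. The summand $1$ gives $U$. If $\delta\le1$ and $|k|\le c$, then $f=-\frac12\|\psi_{p-k}-\psi_p\|^2$. Hence, for $\delta\le1$, we have $|\partial_k^\alpha f|\le C|g||k|^{2-|\alpha|}$ for $|\alpha|\le2$, and
$$\|u_pf/h\|_{\mathsf H^2}\le C|g|\gamma .$$
For $\delta>1$, this norm is at most $C|g|$ and $\Theta\ge c$. So the term containing $f$ is $O_*(|g|)$.

The terms with $m=0<n$ are the adjoints of those just treated. ∎

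### IV.2 The damped propagator

Let $G_\nu=(T-z-i\nu)^{-1}$ and $h_y(k)=e^{-ik\cdot y}h(k)$. Fix a compactly supported smooth cutoff $\tilde\chi=\chi_1(\mathbf p)\chi_2(H^f)$. We take it equal to one on the support of $\chi$ and on all points reached from there by the emission of one boson with $|k|\le\Lambda$.

For a function $F(p,r)$,
$$b_{k'}Fb_k^*=\delta(k-k')F_k+b_k^*(F_k)_{k'}b_{k'}. \tag{IV.2}$$
We call the two terms the *direct* part and the *exchange* part.

**Lemma IV.2.**

*(a) The direct and exchange parts of $b(h_y)\tilde\chi e^{-itT}b^*(h_{y'})$ have norm at most $C\langle t\rangle^{-3/2}$, for $t\ge0$ and all $y,y'$.*

*(b) For $s'>1$, the operator $A_{s'}G_\nu A_{s'}^*$ is bounded and Hölder continuous in $\nu\in[0,1]$, uniformly in $z$.*

*(c) $\|Gf\|_*\le C\|f\|^*$.*

*Proof.* (a) For the direct part, use Lemma III.2(b). For the exchange part, the operator $\mathbf 1(H^f\le R)B$ is bounded. It therefore suffices to bound, at fixed $(p,r)$, the scalar operator with kernel
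$$(\chi_1e^{-it\mathcal E})(p-k-k')\,\chi_2(r+|k|+|k'|)\,e^{-it(r+|k|+|k'|)} .$$
Write $\chi_2$ as a Fourier integral and apply Lemma III.2(c).

(b) The operator $A_j\tilde\chi e^{-itT}A_j^*$ is uniformly bounded for $j=0$. By (a), it is $O(\langle t\rangle^{-3/2})$ for $j>3/2$. By interpolation, it is $O(\langle t\rangle^{-1-c})$ for $j=s'$. Now integrate over $t$. On the support of $1-\tilde\chi$, use $|G_\nu|\le C(1+H^0)^{-1}$.

(c) We have $\operatorname{Im}G=(\Gamma+\eta)|G|^2$ and $|S|\le C\gamma$. Also $\gamma^2\le C\Gamma$ where $H^0\le\Sigma+2$. These facts imply
$$\Theta^2|G|\le C,\qquad\Theta^2|G|^2\le C\operatorname{Im}G+C(1+H^0)^{-1}. \tag{IV.3}$$
Together with (b), this bounds $\Theta G\Theta$, $\Theta GA^*$, $AG\Theta$ and $AGA^*$. ∎

### IV.3 The golden rule

We call a real kernel $v(p,r,k)$ *admissible* if it is supported in
$$p^2/2+r\le\Sigma+4,\qquad|k|\le\min(\Lambda,Cq),$$
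and if $v$ and its $r$-derivatives satisfy (III.1), up to total order four. We associate with it the operator $V=\int b_k^*\,v(\mathbf p,H^f,k)\,dk$. The vertex $U$ is an example.

A dyadic partition of unity gives $v=\sum v_a$, with $a=1,\frac12,\frac14,\dots$. The pieces $v_a$ are uniformly admissible and supported where $q\sim a$. Let $\mathbf 1_v$ be the projection onto the $(p,r)$-support of $v$. Then
$$\|V\Phi\|\le C\|\gamma\mathbf 1_v\Phi\|\le C\|\Phi\|_\Gamma, \tag{IV.4}$$
$$V=A_2^*M,\qquad\|M\Phi\|\le C\|q^{-2}\gamma\mathbf 1_v\Phi\|, \tag{IV.5}$$
$$V_a=\int b^*(h_y)\,f_y(\mathbf p,H^f)\,\mathbf 1_{v_a}\,dy,\qquad\int\sup|f_y|\,dy\le C|g|a^{\beta-1/2}. \tag{IV.6}$$
The first two bounds follow from (III.2) and (III.3). The third follows by Fourier transforming $v_a/h$ in $k$, which gives $|f_y|\le C|g|a^{\beta+5/2}(1+a|y|)^{-4}$.

**Lemma IV.3.** *Let $v$ be admissible.*

*(a) For every $z$ in the upper half plane,*
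$$\|(\operatorname{Im}G)^{1/2}V\Phi\|\le C\|\Phi\|_\Gamma+C|g|^\epsilon\|A\Phi\| .$$

*(b) For $z$ as in (III.6), $V^*GV=S[v]+O_*(|g|^{2\epsilon})$.*

*Proof.* Split $V^*GV$ according to (IV.2).

*The exchange part.* In $V_{a'}^*GV_a$, write $G=(G-G_\nu)+G_\nu$, with
$$\nu=(aa')^3(|g|aa')^{4\epsilon}.$$
The first summand is $i\int_0^\infty(1-e^{-\nu t})e^{itz}e^{-itT}dt$. By (IV.6) and Lemma IV.2(a), the matrix element of its exchange part between $\Psi$ and $\Phi$ is at most
$$Cg^2(aa')^{\beta-1/2}\nu^{1/2}\|\mathbf 1_{v_{a'}}\Psi\|\|\mathbf 1_{v_a}\Phi\|\le C(|g|aa')^{2\epsilon}\|\Psi\|_\Gamma\|\Phi\|_\Gamma .$$

The exchange part of the second summand is $B^*XB$. At fixed $(p,r)$, the operator $X$ has the scalar kernel
$$\frac{v_{a'}(p-k,r+|k|,k')\;v_a(p-k',r+|k'|,k)}{h(k)h(k')\,\zeta},\qquad\zeta=\mathcal E(p-k-k')+r+|k|+|k'|-z-i\nu .$$
This kernel is supported in $|k|\le Ca$, $|k'|\le Ca'$. Since $\nu\le\min(a,a')$, its derivatives of order $j\le3$ are bounded by
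$$Cg^2(aa')^{\beta-1/2}\,\nu^{-j}\,(|\operatorname{Re}\zeta|+\nu)^{-1}.$$
Schur's test and Lemma III.2(a) show that $X$ maps $L^2\to\mathsf H^j$ and $\mathsf H^{-j}\to L^2$ with norm at most $Cg^2(aa')^{\beta+1/2}\nu^{-j}\log(2/\nu)$. By interpolation and (III.4),
$$\|X\|_{\mathsf H^{-s}\to\mathsf H^s}\le Cg^2(aa')^{\beta+1/2}\nu^{-2s}\log(2/\nu)\le C(|g|aa')^{2\epsilon}.$$
Summing over $a$ and $a'$, we bound the exchange part by
$$C|g|^{2\epsilon}\big(\|\Psi\|_\Gamma\|\Phi\|_\Gamma+\|A\Psi\|\|A\Phi\|\big),$$
for every $z$ in the upper half plane.

*The direct part.* It equals $\Pi(-\delta+i\eta)$, where
$$\Pi(\zeta)=\int\frac{v^2\,dk}{\Delta-S(p-k)-\zeta},\qquad\Pi^0(\zeta)=\int\frac{v^2\,dk}{\Delta-\zeta}.$$
Lemma III.2(b), with $d=2\beta$, gives in the upper half plane
$$|\Pi(\zeta)-\Pi(\zeta')|\le C\gamma^2q^{-3/2}|\zeta-\zeta'|^{1/2}. \tag{IV.7}$$
On the support of $v$ we have $q(p-k)\le Cq$. For $\operatorname{Im}\zeta\ge\ell$, it follows that
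$$|\Pi(\zeta)-\Pi^0(\zeta)|\le Cg^2q^{2\beta+3}\,|g|^{7/4}q^{2\beta}\,\ell^{-2}\le C|g|\gamma^2 . \tag{IV.8}$$
Note that $q^{-3/2}\ell^{1/2}=|g|^{1/8}$. By (IV.7), (IV.8) and Lemma III.2(a),
$$\operatorname{Im}\Pi(\zeta)\le\operatorname{Im}\Pi^0(\zeta+i\ell)+C\gamma^2\le C\gamma^2 .$$
This proves (a).

Finally, $|\zeta-i\ell|^{1/2}\le C(\ell^{1/2}+\ell^{-3/2}|\zeta|^2)$, so that
$$|\Pi(\zeta)-\Pi^0(i\ell)|\le C|g|^{1/8}(\gamma^2+|\zeta|^2).$$
At $\zeta=-\delta+i\eta$, the right side is at most $C|g|^{1/8}\Theta^2$ on the support of $v$. Since $\Pi^0(i\ell)=S[v]$, this proves (b). ∎

### IV.4 The Cerenkov cascade

**Lemma IV.4.** *There is $\theta_*<1$, independent of $g$, $P$ and $z$, such that*
$$\|GU\Phi\|_\Gamma\le\theta_*\|\Phi\|_\Gamma+C|g|^\epsilon\|\Phi\|_*, \tag{IV.9}$$
$$\|GU\Phi\|_*\le C\|\Phi\|_\Gamma+C|g|^\epsilon\|\Phi\|_* . \tag{IV.10}$$
*The same bounds hold with $G^*$ in place of $G$.*

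*Proof.* Complex conjugation in momentum space exchanges $G$ and $G^*$, and it preserves $U$ and the norms. So it suffices to treat $G$.

*Proof of (IV.9).* Let $\vartheta\in[0,1]$ be a smooth function of $|k|/(q+q^2/2)$, equal to $1$ below $5/4$ and to $0$ above $7/5$. Then $e^{-H^f}U=V'+V''$, with the admissible kernels
$$v'=\chi u_p\,e^{-r-|k|}\vartheta,\qquad v''=\chi u_p\,e^{-r-|k|}(1-\vartheta).$$
On the shell (III.5), we have $\vartheta=0$ if $q\le q_1$, and $e^{-|k|}\le e^{-q_1}$ otherwise. By Lemma III.3, there is $\theta_*<1$ with $\operatorname{Im}S[v']\le\theta_*^2e^{-2r}\Gamma$. Lemma IV.3(b) gives
$$\|\Gamma^{1/2}GV'\Phi\|^2\le\langle V'\Phi,\operatorname{Im}G\,V'\Phi\rangle\le\theta_*^2\|\Phi\|_\Gamma^2+C|g|^{2\epsilon}\|\Phi\|_*^2 .$$

The kernel $v''$ describes emissions that cross the threshold when energy is conserved. Indeed, suppose $v''\ne0$ and $\Gamma(p-k)>0$. Then $|p-k|>P_c$, and (P1) gives
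$$\Delta\ge|k|-(1+Cg^2)(q+q^2/2)\ge q/5 .$$
Split $\Phi=\Phi_1+\Phi_2$, with $\Phi_1=\mathbf 1(|\delta|\le q/10)\Phi$. On $\Phi_1$, the kernel of $\Gamma^{1/2}GV''$ is bounded by $C\gamma q^{-1}|v''|\le C|g||v''|$. By (III.2), this contributes at most $C|g|\|\Phi\|_*$. For $\Phi_2$, Lemma IV.2(c) and (IV.5) give
$$\|\Gamma^{1/2}GV''\Phi_2\|\le C|g|\,\|q^{\beta-1}\mathbf 1_{v''}\Phi_2\|\le C|g|\,\|\Theta\Phi\| .$$
This proves (IV.9).

*Proof of (IV.10).* Put $\mathcal N=\|\Phi\|_\Gamma+|g|^\epsilon\|\Phi\|_*$. By (IV.3), (IV.4) and Lemma IV.3(a), we have $\|\Theta GU\Phi\|\le C\mathcal N$. It remains to show that $\|AGU_a\Phi\|\le Ca^c\mathcal N$ for each dyadic piece $U_a$, with kernel $v_a$. Let $\nu=a^{3+2\epsilon}$.

*Step 1: short times.* We have
$$(BG_\nu U_a\Phi)(k)=h(k)(G_\nu)_k\,v_a(\mathbf p,H^f,k)\Phi+(G_\nu U_a)_k(B\Phi)(k),$$
where the index $k$ shifts every argument $(\mathbf p,H^f)$.

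For the first term, use the embedding $L^{6/5}\subset\mathsf H^{-s}$ at fixed $(p,r)$. By Lemma III.2(a), the $L^{6/5}$ norm of the coefficient is at most
$$C|g|a^{\beta+1/2}(a^2\nu^{-1/5})^{5/6}\le Ca^{1/2}\,|g|a^{\beta+1}.$$

In the second term, the $k$-derivatives of $(G_\nu U_a)_k$ of order $0,1,2$ are bounded by $C|g|a^{\beta+1}\nu^{-1}$ times $1$, $\nu^{-1}$ and $\nu^{-2}+(\nu|k|)^{-1}$, respectively. By Hardy's inequality, interpolation and duality, this multiplier acts on $\mathsf H^{-s}$ with norm at most
$$C|g|a^{\beta+1}\nu^{-1-s}\le C|g|a^\epsilon .$$
Hence $\|AG_\nu U_a\Phi\|\le Ca^\epsilon\mathcal N$.

*Step 2: long times, rapidly decaying weight.* By (IV.6) and Lemma IV.2(a),
$$\|A_2(G-G_\nu)U_a\Phi\|\le C\nu^{1/2}a^{-3/2}\|\Phi\|_\Gamma\le Ca^\epsilon\mathcal N .$$

*Step 3: long times, slowly decaying weight.* Fix $s'\in(1,s)$. By (IV.5) and Lemma IV.2(b),
$$\|A_{s'}(G-G_{\nu_0})U_a\Phi\|\le C\nu_0^{\,c}a^{-2}\|\Phi\|_\Gamma\le C\mathcal N,$$
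provided $\nu_0\le\nu$ is a sufficiently high fixed power of $a$.

Next, $G_\nu-G_{\nu_0}=i\int_{\nu_0}^\nu G_\mu^2\,d\mu$ and $\mu|G_\mu|^2\le\operatorname{Im}G_\mu$. Lemmas IV.2(b) and IV.3(a) give
$$\|A_{s'}G_\mu\|\le C\mu^{-1/2},\qquad\|G_\mu U_a\Phi\|\le C\mu^{-1/2}\mathcal N .$$
Therefore $\|A_{s'}(G-G_\nu)U_a\Phi\|\le C\log(2/a)\,\mathcal N$.

Since $s'<s<2$, Hölder's inequality and Steps 2 and 3 yield $\|A(G-G_\nu)U_a\Phi\|\le Ca^c\mathcal N$. Together with Step 1, this completes the proof. ∎

**Theorem IV.5.** *For $|g|$ small, uniformly in $P$ and in $z$ as in (III.6),*
$$\|L(z)^{-1}f\|_*\le C\|f\|^* .$$

*Proof.* For a small fixed $c>0$, Lemma IV.4 shows that $GU$ and $G^*U$ are uniform strict contractions for the equivalent norm $\|\cdot\|_\Gamma+c\|\cdot\|_*$. So $1+GU$ has a uniformly bounded inverse on $\mathcal X$, and $1+U^*G$ has one on the dual space. By (III.7) and Lemmas IV.1 and IV.3(b),
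$$L(z)=(1+U^*G)\,G^{-1}(1+GU)+Y,\qquad Y=O_*(|g|^{2\epsilon}). \tag{IV.11}$$
Here we also used $(1-\chi^2)S=O_*(|g|)$. By Lemma IV.2(c), the inverse of the first term satisfies the asserted bound. A Neumann series in $Y$ completes the proof. ∎

## V Asymptotic completeness

We need the following form of Kato's theorem.

**Lemma V.1.** *Let $T$ be a normal operator with spectrum in the closed lower half plane, and let $Z$ be bounded. If $\|Z\operatorname{Im}(T-z)^{-1}Z^*\|\le M$ for all $\operatorname{Im}z>0$, then, for every $\eta>0$,*
$$\frac1{2\pi}\int\|Z(T-\lambda-i\eta)^{-1}\Phi\|^2d\lambda\le\int_0^\infty\|Ze^{-itT}\Phi\|^2dt\le2M\|\Phi\|^2 .$$

For self-adjoint $T$, see [14] or [17, Theorem XIII.25]. The general case follows by applying this to the unitary dilation [19] of the contraction semigroup $e^{-itT}$.

### V.1 Proof of Theorem II.1(i)

Complex conjugation exchanges the two signs of time, so we consider $t\to+\infty$ from now on. Let $\Phi$ be a finite sum of smooth $n$-boson wave functions with compact support in $\{k_i\ne0,\ |P-\bar K|<P_c\}$. If $|P|\le P_c$, we also allow a multiple of $\Omega$. Such vectors are dense in $\mathcal F_P^{as}$.

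On their support, the gradient of $E(P-\bar K)+|K|$ with respect to $k_1$ does not vanish. Pairing with a function in $\mathsf H^2$ and integrating by parts twice gives
$$\|A_2e^{-itH^{as}}\Phi\|=O(t^{-2}). \tag{V.1}$$

On $\mathcal F_P^{as}$, the eigenvalue equation for $\psi_p$ implies
$$H_PJ_P-J_PH_P^{as}=g\int\rho(k)\,J_{P-k}\,b_k\,dk .$$
On vectors of bounded energy, $J_{P-k}$ has two bounded derivatives in $k$, by (P3) and (III.2). By (III.3), the right side applied to a vector $\Phi$ has norm at most $C\|A_2\Phi\|$, with $C$ depending on the energy bound. Cook's argument and (V.1) give the existence of the limit and the intertwining property.

As in (IV.1), the Wick kernels of $J^*J$ are $\langle b(K')\psi_{p-\bar K},b(K)\psi_{p-\bar K'}\rangle$. The kernel with $m=n=0$ equals $1$. To every other kernel, apply (III.3) with $j=2$ in one variable and (III.2) in the others. For vectors of bounded energy this gives
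$$\big|\|J\Phi\|^2-\|\Phi\|^2\big|\le C\|\Phi\|\,\|A_2\Phi\| .$$
By (V.1), $W^+$ is isometric. ∎

### V.2 Proof of Theorem II.1(ii)

The range of $W^+$ reduces $H$. Suppose that $\Psi=\mathbf 1(H\le\Sigma)\Psi$ is a unit vector orthogonal to this range. We derive a contradiction.

*Step 1: smoothness.* We have $L(z)^{-1}=D^{-1}(H-z)^{-1}D^{*-1}$. By Theorem IV.5, Lemma V.1 applies to $H$ with
$$Z=AD^{-1}\mathbf 1(H\le\Sigma)\qquad\text{and}\qquad Z=\gamma D^{-1}\mathbf 1(H\le\Sigma).$$
For $z$ outside the region (III.6), the required bound is trivial. Replacing $\Psi$ by $e^{-it_0H}\Psi$ with $t_0$ large, we may assume that
$$\int_0^\infty\|\gamma D^{-1}e^{-itH}\Psi\|^2dt\le|g|^{4\epsilon}.$$
Let $\Phi=\Phi(z)=D^{-1}(H-z)^{-1}\Psi$, so that $L(z)\Phi=D^*\Psi$. Lemma IV.1, (IV.4) and (IV.5) give
$$\|(1+H^0)^{-1/2}\delta\Phi\|\le C\big(1+\eta\|\Phi\|+\|\gamma\Phi\|+\|A\Phi\|\big)+C|g|\|\Phi\|_* .$$
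Moreover, $\eta\int\|\Phi\|^2d\lambda\le C$. Consequently, uniformly in $\eta$,
$$\int_I\|\Phi\|_*^2\,d\lambda\le C,\qquad\int_I\|\gamma\Phi\|^2d\lambda\le C|g|^{4\epsilon}. \tag{V.2}$$

*Step 2: comparison with the damped evolution.* By (IV.11),
$$\Phi=GD^*\Psi-Gf-GU\Phi,\qquad f:=Y\Phi+U^*(1+GU)\Phi . \tag{V.3}$$
It follows that
$$(1+U^*G)f=Y\Phi+f_0,\qquad f_0:=U^*GD^*\Psi . \tag{V.4}$$
Let $\mathcal M=\big(\gamma^2+|g|^{2\epsilon}(\eta+A^*A)\big)^{1/2}$, which does not depend on $\lambda$. By Lemma IV.3(a), Lemma V.1 applies to $T$ with $Z=\mathcal M^{-1}U^*$. Hence
$$F(\lambda):=\|\Phi\|_*+\|\mathcal M^{-1}f_0\|\qquad\text{satisfies}\qquad\int_IF^2d\lambda\le C .$$
Equation (V.4) first gives $\|f\|^*\le CF$. Using it once more, together with (IV.10) for $G^*U$, we obtain
$$|\langle\Xi,f\rangle|\le C\big(\|\gamma\Xi\|+|g|^\epsilon\|\Xi\|_*\big)F,\qquad\Xi\in\mathcal X. \tag{V.5}$$

Let $Q=\mathbf 1(\gamma\le|g|^\epsilon\sqrt\eta)$, and take $\Xi=\sqrt\eta\,G^*Q\varphi$ with $\|\varphi\|=1$. Then $\|\gamma\Xi\|\le|g|^\epsilon$, and $\|\Xi\|_*\le C$ by Lemma IV.2(c). So (V.5) gives $\sqrt\eta\|QGf\|\le C|g|^\epsilon F$.

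The last term in (V.3) is controlled by (IV.10). In addition, $\sqrt\eta\|(1-Q)\Phi\|\le|g|^{-\epsilon}\|\gamma\Phi\|$. With (V.2), we conclude that
$$\eta\int_I\|\Phi-QGD^*\Psi\|^2d\lambda\le C|g|^{2\epsilon}. \tag{V.6}$$

*Step 3: the limit $\eta\to0$.* The projection $Q$ converges strongly to $\mathbf 1(|\mathbf p|\le P_c)$, and $T=H^{as}$ on the range of the limit. Also $\eta\int|G|^2d\lambda\le\pi$, and $|G|\le C$ where $H^{as}>\Sigma+2$ and $\lambda\in I$. Up to an error $o(1)$, we may therefore replace $QGD^*\Psi$ in (V.6) by $(H^{as}-z)^{-1}\Phi_0$, where
$$\Phi_0=\mathbf 1(H^{as}\le\Sigma+2)\,\mathbf 1(|\mathbf p|\le P_c)\,D^*\Psi .$$
Now $\frac\eta\pi\int_{\mathbb R}\|(H-z)^{-1}\Psi\|^2d\lambda=1$, and the part of this integral outside $I$ tends to zero. Hence
$$\frac\eta\pi\int_{\mathbb R}\big\langle(H-z)^{-1}\Psi,\,D(H^{as}-z)^{-1}\Phi_0\big\rangle\,d\lambda=1+O(|g|^\epsilon)+o(1).$$
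We have $D=J$ on vectors with $H^{as}\le\Sigma+2$. By Plancherel's theorem, the left side equals
$$2\eta\int_0^\infty e^{-2\eta t}\langle\Psi,e^{itH}Je^{-itH^{as}}\Phi_0\rangle\,dt .$$
This tends to $\langle\Psi,W^+\Phi_0\rangle=0$, a contradiction for $|g|$ small. ∎

### V.3 Proof of the corollaries

On the $n$-boson sector with $n\ge1$, the operator $H_P^{as}$ is multiplication by $E(P-\bar K)+|K|$. It is absolutely continuous there, by Lemma III.2(a). The vacuum belongs to $\mathcal F_P^{as}$ exactly when $|P|\le P_c$. In that case $H_P^{as}\ge E(P)$ on $\mathcal F_P^{as}$, because $|\nabla E|\le1$ on the ball $|p|\le P_c$. This proves Corollary II.2.

For Corollary II.3, Theorem II.1 gives $\Psi_t-De^{-itH^{as}}W^{+*}\Psi\to0$. The operator $e^{il\cdot x/t}$ translates $P$ by $l/t$, and $D_P$ is Lipschitz in $P$. Therefore $\|[e^{il\cdot x/t},D]\|=O(1/t)$. Since
$$e^{itH^{as}}e^{il\cdot x/t}e^{-itH^{as}}\longrightarrow e^{il\cdot\nabla E(\mathbf p)}\quad\text{strongly},$$
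the asymptotic velocity exists. Its modulus is below one, because $\mathbf 1(|\mathbf p|=P_c)=0$ on $L^2(\mathbb R^3_P;\mathcal F)$.

The bound on the boson number holds because $H^{as}$ commutes with $N$ and the Wick series of $D$ converges in norm. ∎

## VI Appendix

### VI.1 Proof of Proposition III.1

We use the pull-through formula, as in [9]. The additional point is a quadratic energy gap that persists when the velocity reaches one.

Let $\theta$ be smooth with values in $[0,1]$, equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$. Set
$$\rho_\sigma(k)=\rho(k)\,\theta(|k|/\sigma)\,(1-\theta(3\sigma)),\qquad\rho_0=\rho .$$
For $0<\sigma\le1$, let $H_{p,\sigma}$ be the fiber Hamiltonian with form factor $\rho_\sigma$, acting on the Fock space $\mathcal F_\sigma$ over $\{|k|\ge\sigma\}$. Let $e=e_\sigma(|p|)$ be the bottom of its spectrum. We call $(p,\sigma)$ *gapped* if $|p|\le3$ and
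$$e_\sigma(|p-k|)+\omega-e_\sigma(|p|)\ge\tfrac1{64}\min(\omega,\omega^2)\qquad\text{whenever }\omega\ge\max(\sigma,|k|). \tag{VI.1}$$

*Step 1: the ground state at a gapped point.* For $\sigma\le|k_i|\le\Lambda$, the resolvent $R(K)=(H_{p-\bar K,\sigma}+|K|-e)^{-1}$ satisfies $\|R(K)\|\le C/\sum|k_i|^2$. The pull-through formula reads
$$b_k\varphi=R(k)\big(b_k(H_{p,\sigma}-e)\varphi-g\rho_\sigma(k)\varphi\big). \tag{VI.2}$$
If $\varphi$ has energy at most $e+\kappa$, it gives $\|N^{1/2}\varphi\|\le(C_\sigma\kappa+C|g|)\|\varphi\|$. For small $\kappa$, no such nonzero vector is orthogonal to $\Omega$. Thus $e$ is an isolated simple eigenvalue.

Let $\varphi$ be the real eigenvector with $\langle\Omega,\varphi\rangle=1$, and let $\psi=\varphi/\|\varphi\|$. By (VI.2), it lies in $\mathcal F_{2\sigma}$. The Hilbert space can therefore be kept fixed when $\sigma$ is varied slightly, and $e$ and $\varphi$ are smooth in $(p,\sigma)$.

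*Step 2: uniform bounds.* Let $\partial$ denote either a derivative in $(p,\sigma)$, or a total $p$-derivative along a graph $\sigma=\sigma(p)$ with $|\partial^j\sigma|\le C\sigma^{1-j}$. In both cases $|\partial^j\rho_\sigma|\le C|k|^{\beta-j}$.

The particle momentum and the field operators are relatively bounded with respect to the Hamiltonian. As long as the derivatives of $e$ are bounded, each derivative of $R(K)$ therefore costs at most a factor $C/\sum|k_i|^2$. Each derivative in $k_1$ costs at most $C|k_1|^{-2}$.

Put $x_j=\|N^{1/2}\partial^j\varphi\|$ and $y_j=|\partial^j(e-p^2/2)|$, and note that $\|\partial^j(\varphi-\Omega)\|\le x_j$. Differentiate the identities
$$b_k\varphi=-g\rho_\sigma(k)R(k)\varphi,\qquad e=p^2/2+g\langle b^*(\rho_\sigma)\Omega,\varphi\rangle .$$
Since $|k|^{\beta-6}$ is locally square integrable, we obtain successively for $j=0,1,2$
$$x_j\le C|g|(1+x_j+y_j),\qquad y_j\le C|g|(|g|+x_j).$$
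So $x_j\le C|g|$ and $y_j\le Cg^2$.

Next, differentiate twice the Feynman–Hellmann formula
$$\partial(e-p^2/2)=\big\langle\psi,\big(-\partial p\cdot P^f+g\phi(\partial\rho_\sigma)\big)\psi\big\rangle .$$
Since $|P^f|\le\Lambda N$ on the vectors that occur, this gives $y_3\le Cg^2$. The previous argument then yields $x_3\le C|g|\sigma^{-2}$.

Iterating the pull-through formula, we find
$$b(K)\psi=(-g)^n\prod_i\rho_\sigma(k_i)\sum_{\pi\in S_n}R(k_{\pi1},\dots,k_{\pi n})\cdots R(k_{\pi1})\,\psi .$$
We combine the derivative bounds above with the identity
$$\sum_\pi\prod_j(t_{\pi1}+\dots+t_{\pi j})^{-1}=\prod_it_i^{-1},\qquad t_i=|k_i|^2 .$$
This proves the bounds of (P3) without the factor $N+1$. That factor is included by integrating over two more boson variables.

*Step 3: the gapped region.* The function $e_\sigma(r)-r^2/2$ is concave, being an infimum of affine functions. At $g=0$,
$$e_\sigma(r)=\min\Big\{\tfrac12r^2,\ \min_{\omega\ge\sigma}\big(\omega+\tfrac12(r-\omega)_+^2\big)\Big\},$$
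which is nondecreasing in $r$. The coupling changes $e_\sigma$ by $O(|g|)$ on $[0,11]$. Concavity then implies $e_\sigma'\ge-1/2$ on $[0,10]$. So the left side of (VI.1) is at least $\omega/4$ when $|p|\le3$ and $|p-k|\ge|p|$. For $\omega\ge7$, this follows instead from $-Cg^2\le e_\sigma(r)\le r^2/2$. In particular, $p=0$ is gapped.

Let $[0,r_*)$ be the maximal interval on which $e_\sigma$ is $C^2$, $e_\sigma''\ge1/2$ and $e_\sigma'\le1+\sigma/16$. Then $0<r_*<2.2$. If $|p|\le r_*$ and $d=|p|-|p-k|\in[0,\omega]$, the left side of (VI.1) is at least
$$\omega-d-\frac{\sigma d}{16}+\frac{d^2}4\ \ge\ \begin{cases}\omega/4,&d\le\omega/2,\\ \omega^2/32,&d\ge\omega/2.\end{cases}$$
Since $\omega\ge\sigma$, continuity shows that (VI.1) persists slightly beyond $r_*$. By Step 2, $e_\sigma''=1+O(g^2)$ there. Maximality therefore forces $e_\sigma'(r_*)=1+\sigma/16$.

Let $P_\sigma<r_*$ be the solution of $e_\sigma'(P_\sigma)=1$. Step 2 gives $|\partial_\sigma P_\sigma|\le Cg^2$. Thus $P_c=\lim_{\sigma\to0}P_\sigma$ exists, and every $(p,\sigma)$ with $|p|\le P_c+\sigma/32$ is gapped.

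*Step 4: removal of the cutoff.* Choose a smooth function $m(x)\ge\max(1,x)$, equal to $1$ for $x\le0$ and to $x$ for $x\ge2$. Put
$$\sigma_\kappa(p)=32\kappa\,m\big((|p|-P_c)/\kappa\big).$$
Where $\sigma_\kappa\le1$, the points $(p,\sigma_\kappa(p))$ are gapped. Elsewhere $\rho_{\sigma_\kappa}=0$, and we set $\psi=\Omega$ and $e=p^2/2$. The bounds of Step 2 hold uniformly in $\kappa$.

As $\kappa\to0$, we have $\sigma_\kappa\to32q$. Since $e$ and $(N+1)\psi$ are Lipschitz in $\sigma$, they converge, and the limits $e(p)$ and $\psi_p$ inherit the derivative bounds. With $u_p=g(\rho-\rho_{32q})$,
$$H_p\psi_p=e(p)\psi_p+\phi(u_p)\psi_p .$$
Define $E=e+\langle\psi_p,\phi(u_p)\psi_p\rangle$. Only frequencies $|k|\sim q$ contribute to the added term, which vanishes unless $0<q<1/32$. By Step 2, its derivatives of order $j\le3$ are $O(g^2q^{2\beta+1-2j})$. Properties (P1)–(P3) follow. ∎

### VI.2 Proof of Lemma III.2

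(a) For $|p|\le1/4$, the radial derivative of $\operatorname{Re}\mathcal E(p-k)+|k|$ is at least $1/2$, and we use polar coordinates. For $|p|\ge1/4$, we use $\omega=|k|$ and $\varrho=|p-k|$. After integration over the azimuth,
$$dk=2\pi|p|^{-1}\varrho\,\omega\,d\varrho\,d\omega,\qquad\big||p|-\omega\big|\le\varrho\le|p|+\omega . \tag{VI.3}$$
The claim follows because $\varrho\,d\varrho$ is comparable to $d\operatorname{Re}\mathcal E(\varrho)$.

(b) By a dyadic decomposition, it suffices to treat $d=0$ and $F$ supported where $|k|\sim a$. Let
$$\varphi=\mathcal E(p-k)+|k|-y\cdot k/t,\qquad v=\nabla\operatorname{Re}\varphi .$$
The Hessian of $\operatorname{Re}\varphi$ is at least $\frac12+(1-\hat k\otimes\hat k)/|k|$. So $k\mapsto v$ is injective, with Jacobian at least $ca^{-2}$. Moreover, $|\partial^2\varphi|\le C/a$ and $|\partial^3\varphi|\le C/a^2$.

Put $\varrho=(ta)^{-1/2}$. If $\varrho\ge1$, the integral is at most $Ca^3\le Ca^2\varrho^3$. Otherwise, insert the cutoff $\theta(|v|/\varrho)$. The part removed by the cutoff is at most $Ca^2\varrho^3$. In the remaining part, integrate by parts twice along the vector field $\overline{\nabla\varphi}/|\nabla\varphi|^2$, and use $|e^{-it\varphi}|\le1$. This gives the bound
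$$C(ta)^{-2}\int_{|k|\sim a,\ |v|\ge\varrho}(|v|^{-4}+1)\,dk\le Ca^2\varrho^3=Ca^{1/2}t^{-3/2}.$$

(c) The same argument, with $a=1$ and without the term $|k|$, bounds the Fourier transform of $Fe^{-it\mathcal E}$ by $C_Ft^{-3/2}$. The operator in question is a convolution composed with a reflection. ∎

### VI.3 Proof of Lemma III.3

For $0<q\le1$ and $j\le3$, differentiation under the integral gives
$$|\partial^jS|\le Cg^2q^{2\beta+3}\ell^{-1-j}=C|g|^{2-(1+j)/4}q^{2\beta-3j}.$$
These bounds vanish as $q\to0$. For $q\ge1$, the same estimate holds without the power of $q$. The bound $\Gamma\le C\gamma^2$ follows from Lemma III.2(a).

Choose $q_1$ so small that $|\rho(k)|\ge c|k|^\beta$ for $|k|\le2q_1$. On the shell (III.5), we have $u_p=g\rho$, and $\omega=|k|$ is comparable to $q$. At fixed $\omega$, consider the two endpoints of the range of $\varrho$ in (VI.3). At the upper endpoint, $\Delta\ge\omega$. At the lower endpoint, (P1) gives
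$$\Delta\le-\omega q(1-Cg^2)+\tfrac12\omega^2(1+Cg^2)\le-\omega q/10 .$$
For small $g$, the range of $\Delta$ therefore contains $[-\ell,\ell]$. Hence the shell contributes at least
$$cg^2\int\omega^{2\beta+1}d\omega\int_{-\ell}^{\ell}\frac{\ell\,d\Delta}{\Delta^2+\ell^2}\ge c\gamma^2$$
to $\Gamma$, where the $\omega$-integral runs over (III.5). ∎
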